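# Finite time blow-up for defocusing energy subcritical Schrödinger equations with unbounded potentials

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

When a potential $V$ grows at most quadratically, the Schrödinger flow of $H=-\Delta+V$ gains locally half a derivative. This was shown by Doi [D] in the whole space and by Robbiano–Zuily [R-Z1] outside non trapping obstacles. For such potentials $V\ge0$, the defocusing equation
$$i\partial_tu=-\Delta u+V(x)u+|u|^\alpha u,\qquad x\in\mathbb R^3,\tag{1.1}$$
is globally well posed in the whole energy subcritical range $\alpha<4$ (Oh [Oh], Carles [C]; see Jao [J] for $\alpha=4$).

If $V$ grows like $|x|^m$ with $m>2$, the gain drops to $1/m$ derivatives (Yajima–Zhang [Y-Z], Robbiano–Zuily [R-Z2]) and the Strichartz estimates suffer a loss ([Y-Z], Mizutani [Mi]). Global existence is then known for $\alpha<2+4/m$, see [C, Section 3]. Since the energy is coercive and subcritical up to $\alpha=4$, one could take this restriction for a defect of the method. We prove that it is sharp: for every $\alpha$ between $2+4/m$ and $4$, Schwartz data can blow up in finite time.

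To our knowledge, the singularities found so far for defocusing equations of this type need a supercritical power. See Merle–Raphaël–Rodnianski–Szeftel [MRRS], Buck–Carballeira–Gómez-Serrano–Shi [BCGS] and, for systems, Tao [T]. The subcritical resonant cascades of [CKSTT] and Chen [Ch] concern global solutions.

Here is the mechanism. A radial wave of frequency $N$ returns to the origin about $N^{1-2/m}$ times per unit time. If it has unit energy and refocuses at scale $1/N$, each passage adds $N^{\alpha/2-2}$ to its nonlinear phase. The resulting nonlinear times are summable over dyadic $N$ exactly when $\alpha>2+4/m$. To obtain a singularity we must steer the wave using a potential which does not depend on time.

We first solve a control problem for a resonant model. We then encode the control in the fine distribution of the eigenvalues of $H$, so that the linear flow replays it as a sequence of echoes. The errors are corrected at each scale by parameters in $V$, selected by a fixed point theorem.

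Producing echoes by shaping a spectral density is an idea from optics [ASRG]. We also use Abel's recovery of a potential from its period [L-L] and an argument from the Plotkin–Rudin theory of $L^p$ isometries [Ru].

Section 2 contains the statement and Section 3 the control problem. The potentials are built in Section 4. Sections 5 and 6 give the function spaces and the description of the linear flow. Sections 7 and 8 carry out the argument by contradiction. Four technical lemmas are proved in the appendix.

## 2. Statement of the result

Let $m>2$. We consider real potentials $V\in C^\infty(\mathbb R^3)$ such that, for some $c>0$ and all multi-indices $\beta$,
$$V(x)\ge c|x|^m,\qquad |\partial^\beta V(x)|\le C_\beta\langle x\rangle^{m-|\beta|}.\tag{2.1}$$
Then $H$ is self adjoint on $\mathcal D=\{u\in H^2:|x|^mu\in L^2\}$.

Let $\alpha>2$ and $F(z)=|z|^\alpha z$. The map $F$ is Lipschitz on bounded subsets of $\mathcal D$, and $\|F(u)\|_{\mathcal D}\le C\|u\|_{L^\infty}^\alpha\|u\|_{\mathcal D}$. So each $u_0\in\mathcal D$ gives a unique maximal solution $u\in C([0,T^*),\mathcal D)$ of (1.1). It conserves the mass and the energy
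$$\int|\nabla u|^2+V|u|^2+\frac2{\alpha+2}|u|^{\alpha+2}.$$

**Theorem 2.1.** *Let $m>2$ and $2+4/m<\alpha<4$. There exist a radial potential $V$, increasing in $|x|$ and satisfying (2.1), and a radial $u_0\in\mathcal S(\mathbb R^3)$ such that*
$$T^*<+\infty,\qquad\int_0^{T^*}\|u(t)\|_{L^\infty}^\alpha\,dt=+\infty.$$
*The datum is a finite combination of eigenfunctions of $H$. The pair $(V,u_0)$ can be chosen so that the mass, the energy and $T^*$ are arbitrarily small.*

**Remarks 2.2.**

(i) Together with the result recalled above, this shows that $2+4/m$ is the threshold for global existence in the class (2.1).

(ii) The range of $\alpha$ is nonempty for every $m>2$. Thus the exponent $2$ in the growth assumption of [D] and [R-Z1] is the largest one under which the subcritical theory holds in general.

(iii) The potential is specially constructed. We make no claim about $V=|x|^m$, nor about $\alpha=2+4/m$ or $\alpha=4$.

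From now on all functions of $x$ are radial, $\langle u,v\rangle=\int_0^\infty u\bar v\,r^2dr$, and $q=\alpha+2$.

## 3. The model system moves energy upwards

Put $\psi(E,r)=\pi^{-1/2}E^{-1/4}r^{-1}\sin(r\sqrt E)$. For $f(\nu,E)$ in $L^2$, supported in a fixed compact subset of $\mathbb R\times(0,\infty)$, set
$$\mathcal Ef(\sigma,\tau,r)=\iint e^{-i\sigma\nu-i\tau E}\psi(E,r)f(\nu,E)\,d\nu\,dE,$$
$$\mathcal N(f)(\nu,E)=\iiint e^{i\sigma\nu+i\tau E}\psi(E,r)F(\mathcal Ef)\,r^2dr\,d\sigma\,d\tau.$$
By the Hausdorff–Young inequality,
$$\|\mathcal Ef(\cdot,\cdot,r)\|_{L^p}\le C\langle r\rangle^{-1}\|f\|_{L^2},\qquad 2\le p\le\infty.\tag{3.1}$$
Since $q>3$, $\mathcal N$ takes values in continuous functions. On each compact set of $(\nu,E)$ it is a $C^1$ map, whose derivative is Lipschitz on bounded sets.

The *flux* of $f$ is $\Phi(f)=\operatorname{Im}(\bar f\,\mathcal N(f))$. For real smooth $\varphi$ we have
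$$\frac d{ds}\|\mathcal E(e^{is\varphi}f)\|_{L^q}^q=q\iint\varphi\,\Phi(e^{is\varphi}f).\tag{3.2}$$
An affine $\varphi$ only translates $\mathcal Ef$ and changes its phase, so fluxes are orthogonal to $1,\nu,E$. Also $\Phi(\bar f)=-\Phi(f)$ and $\Phi(cf)=|c|^q\Phi(f)$. Hence finite sums of fluxes form a real vector space. Let $\Omega=(-1,1)\times(2,3)$.

**Lemma 3.1.** *Every real function in $C_c(\Omega)$ orthogonal to $1,\nu,E$ is a uniform limit of finite sums of fluxes $\Phi(f)$, $f\in C_c^\infty(\Omega)$.*

**Proof.** By the Hahn–Banach theorem, it suffices to show that a measure on $\Omega$ annihilating these fluxes has an affine density.

Up to constant factors, $\Phi$ commutes with translations in $\nu$ and dilations in $E$. Averaging over these transformations, we may assume that the measure has a smooth density $\varphi$ on a slightly smaller rectangle. By (3.2), $\|\mathcal E(e^{is\varphi}f)\|_{L^q}$ is then independent of $s$.

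Suppose that a second directional derivative of $\varphi$ does not vanish on a small ball, and take $f\ne0$ supported there. Van der Corput's lemma gives $\sup_{\sigma,\tau}|\mathcal E(e^{is\varphi}f)|\to0$ for each $r$ as $s\to\infty$. By (3.1) and dominated convergence the $L^q$ norm tends to zero, a contradiction. ∎

**Lemma 3.2.** *For every $(\nu_*,E_*)\in\mathbb R\times(0,\infty)$ there is $f\in C_c^\infty(\Omega)$ with $\mathcal N(f)(\nu_*,E_*)\ne0$.*

**Proof.** Suppose not. Let $\mathcal V=\mathcal E(C_c^\infty(\Omega))$ and fix $U\in\mathcal V\setminus\{0\}$. It is real analytic, so it is nonzero almost everywhere. Therefore
$$d\varsigma=e^{i\sigma\nu_*+i\tau E_*}\psi(E_*,r)F(U)\,r^2dr\,d\sigma\,d\tau$$
is a nonzero finite measure. Since $F$ is multiplicative, $\int F(U'/U-z)\,d\varsigma=0$ for all $U'\in\mathcal V$ and $z\in\mathbb C$.

By homogeneity and rotation covariance, the Fourier transform of $F$ on $\mathbb C\setminus\{0\}$ is $c\,\zeta|\zeta|^{-\alpha-4}$. Here $c\ne0$, because $F$ is not a polynomial. So every function $\Theta$ with $\hat\Theta\in C_c^\infty(\mathbb C\setminus\{0\})$ is the convolution of $F$ with a Schwartz function. It follows that $\int\Theta(U'/U)\,d\varsigma=0$.

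The Fourier transform of the image of $\varsigma$ under $U'/U$ is continuous, so it vanishes identically. Thus $\int e^{i\operatorname{Re}(U'/U)}d\varsigma=0$ for all $U'\in\mathcal V$. Consequently the image of $\varsigma$ under any finite family of ratios $U'/U$ is zero.

The functions $e^{-i\sigma\nu-i\tau E}\psi(E,r)$ on $\Omega$ are pairwise non proportional. Hence countably many ratios separate the points of $\{U\ne0\}$, and so generate its Borel sets. We get $\varsigma=0$, a contradiction. ∎

For a large integer $Q$, set
$$\rho=Q^{2m/(m-2)},\qquad\kappa=\rho^{\frac54-\frac1\alpha(\frac12+\frac1m)},\qquad\Omega^+=(-2,2)\times(\rho,4\rho).$$
The assumption $\alpha>2+4/m$ means exactly that $\kappa/\rho\to\infty$ as $Q\to\infty$.

We consider triples $G=(g^0,g^1,g^+)$ of continuous functions on $\overline\Omega,\overline\Omega,\overline{\Omega^+}$. A *control* is a pair $B=(b,b^+)\in C_c(\Omega)\times C_c(\Omega^+)$. It acts by $BG=(bg^0,bg^1,b^+g^+)$. For a triple $f$, put
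$$\mathcal M(f)=\big(\mathcal N(f^0+f^+),\ \mathcal N(f^1+f^+),\ \mathcal N(f^0+f^+)+(Q-1)\mathcal N(f^1+f^+)\big).$$
This describes a high frequency wave $f^+$ which focuses $Q$ times in one period of a low frequency wave. It meets $f^0$ once and $f^1$ the other $Q-1$ times.

**Proposition 3.3.** *For $Q$ large, there exist $L>0$ and controls $B^1(s),\dots,B^{i_0}(s)$, smooth in all variables and supported in fixed compact sets, such that the solution of*
$$i\,G'=\frac1{i_0}\sum_{k=1}^{i_0}\overline{B^k}\,\mathcal M(B^kG),\qquad G(0)=(1,0,0),\tag{3.3}$$
*exists on $[0,L]$ and satisfies $|\kappa g^+(L,\nu,\rho E)-4|<1$ for $(\nu,E)\in\overline\Omega$.*

**Proof.** We may drop the factor $1/i_0$ by rescaling time. By continuous dependence and mollification, it is enough to find continuous controls.

Take $h\in C_c^\infty(\Omega^+)$ with $0\le h\le1$ and $h=1$ on $[-1,1]\times[2\rho,3\rho]$. Lemma 3.2 gives finitely many $f_k\in C_c^\infty(\Omega)$ with $\sum|\mathcal N(f_k)|^2>0$ on $\operatorname{supp}h$. Set
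$$n_k=\frac{h\,\mathcal N(f_k)}{\sum_{k'}|\mathcal N(f_{k'})|^2},\qquad\vartheta_1=\sum_k\operatorname{Im}\big(\bar f_k\,\mathcal N'(f_k)[-in_kh]\big).$$
Differentiating $\sum\Phi(f_k-i\delta n_kh)$ at $\delta=0$ shows that $\vartheta_1+h^2$ is orthogonal to $1,\nu,E$. So these three moments of $\vartheta_1$ are at most $C\rho^2$, with $C$ absolute.

There is a function in $C_c(\Omega)$ with the same moments and of size $C\rho^2$. Lemma 3.1 therefore provides a finite sum $\vartheta_2=\sum\Phi(f_k')$ such that $|\vartheta_1+\vartheta_2|\le C\rho^2$, again with an absolute constant. We fix $Q$ so large that
$$(4/\kappa)^2|\vartheta_1+\vartheta_2|\le1/2.\tag{3.4}$$

For small $\delta>0$, use on $0\le s\le L=4/(\kappa\delta)$ the three families of controls
$$(f_k/g^0,\,-i\delta n_k),\qquad(\bar f_k/g^0,\,0),\qquad\big((\delta^2s)^{1/q}f_k'/g^0,\,0\big).$$
As long as $1/2\le|g^0|\le2$, $|g^1|\le\delta$ and $|g^+|\le1$, the system gives
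$$\partial_sg^1=O(\delta^{\alpha+1}),\qquad\partial_sg^+=\delta h+O(\delta^2).$$
Hence $g^1=O(\delta^\alpha)$ and $g^+=\delta sh+O(\delta)$. The fluxes of $f_k$ and $\bar f_k$ cancel, so
$$\partial_s|g^0|^2=2\delta^2s(\vartheta_1+\vartheta_2)+O(\delta^2).$$
By (3.4), the three bounds persist up to $L$ if $\delta$ is small. Finally $\kappa g^+(L)=4h+O(\delta)$. ∎

## 4. Construction of the potentials

We fix $Q$, $L$, the controls and the solution $G$ of (3.3). We shall choose, in this order,
$$C_0,\ \varepsilon,\ d,\ \eta,\ A,\ J,\ K,\ l_0,\ n_0.$$
The numbers $\varepsilon,d,\eta$ are small, and the last five are large integers.

Constants in $\lesssim$ and $\asymp$ depend only on $m,\alpha,Q,L$ and the controls, and $C_0$ will be such a constant. Constants in $O(\cdot)$ may also depend on $d$ and $A$. We write $o(1)$ for a quantity tending to zero as $n_0\to\infty$, uniformly in the indices and in the parameter $\mu$ introduced below.

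For each *level* $l\ge0$, put
$$N_l=\rho^{l/2},\quad R_l=N_l^{2/m},\quad\omega_l=Q^l=N_l/R_l,\quad\delta_l=\omega_l/N_l^2,$$
$$\gamma_l=\max(1,l/l_0)^{4K},\qquad a_l=(2\pi\gamma_l/\delta_l)^{1/\alpha}.$$
Note that $\gamma_k/\gamma_l\le e^{4K|k-l|/l_0}$ and $\gamma_l\le\omega_l$.

### 4.1 The times of the echoes

For $j\ge2$, choose $t_j$ inductively in the middle third of $(-1/j,-1/(j+1))$ so that
$$|w\cdot t|:=\Big|\sum_kw_kt_k\Big|\ge j^{-K}\tag{4.1}$$
for all integer vectors $w=(w_2,\dots,w_j)$ with $w_j\ne0$ and $|w|=\sum|w_k|\le4A+2$. This is possible for large $K$, since the excluded set has measure at most $2(2j+1)^{4A+2}j^{-K}$. Set
$$\Delta_j=\{|t-t_j|\le j^{-2K}\},\qquad h_j(t)=1+j^{3K}|t-t_j|.$$

We call $j$ an *event* and $n(j)=\lfloor j/J\rfloor$ its *stage*. Take $J$ to be a multiple of $i_0$. Let $s_j=L(j/J-n(j))$, and let $B_j=(b_j,b_j^+)=B^k(s_j)$, where $k\equiv j\pmod{i_0}$.

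Level $l$ is *written* at stage $l-1$ and *read* at stage $l$. Accordingly we put
$$b_{l,j}(\nu,E)=b_j^+(\nu,\rho E)\ \text{ if }n(j)=l-1,\qquad b_{l,j}=b_j\ \text{ if }n(j)=l.$$
Fix $\chi_0\in C_c^\infty((-2,2)\times(1,4))$, with values in $[0,1]$ and equal to $1$ on all their supports.

### 4.2 A density with prescribed correlations

Let $(\pi_k)$ be finitely many smooth nonnegative functions with $\sum\pi_k\le1$, and with equality on $\Omega$. We require that each support has diameter at most $d$ and that $\int_\Omega\pi_k>0$.

Our parameter is a sequence $\mu=(\mu_l)_{l\ge n_0}$ of functions
$$\mu_l=\sum_kz_{l,k}\pi_k,\qquad|z_{l,k}|\le1/2.$$
It ranges over a convex set which is compact in the product topology.

For $l\ge n_0$ and $k=0,1,2,3$, set
$$\zeta_k=\sqrt{L/J}\,\Big(\sum_{n(j)=l-1}b_{l,j}e^{i\nu\gamma_lt_j}+i^k\sum_{n(j)=l}b_{l,j}e^{i\nu\gamma_lt_j}\Big).$$
Let $M_0=(L/J)\sum_j|b_{l,j}|^2$, and let $M\lesssim1$ be a constant with $M\ge M_0$. With $\xi$ a standard complex Gaussian variable, define
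$$P_l(\nu,E)=\chi_0\sum_{k=0}^3\Big(\frac14+\frac12\operatorname{Re}(i^{-k}\mu_l)\Big)\frac{\mathbb E\,|\zeta_k+\sqrt{M-M_0}\,\xi|^{2A}}{A\cdot A!\,M^{A-1}}\ \ge0.$$
For $l<n_0$ we put $P_l=0$. Expanding the powers gives
$$P_l=\sum_wc_w(\nu,E)e^{i\nu\gamma_lw\cdot t}.$$
Here $w$ is supported in the stages $l-1$ and $l$, with $\sum w_j=0$ and $|w|\le2A$. Let $(e_j)$ denote the canonical basis.

**Lemma 4.1.** *In the $C^2$ norm we have $c_w=O(J^{-|w|/2})$ and $c_0=\chi_0M/A+O(J^{-1})$. Moreover, for $j>j'$,*
$$c_{e_j-e_{j'}}=\frac LJ\,\mu_{jj'}\,b_{l,j}\overline{b_{l,j'}}+O(J^{-2}),\tag{4.2}$$
*where $\mu_{jj'}=1$ if $n(j)=n(j')$, and $\mu_{jj'}=\mu_l$ otherwise.*

**Proof.** We have
$$\mathbb E|\zeta+\sqrt a\,\xi|^{2A}=\sum_p\binom Ap^2(A-p)!\,a^{A-p}|\zeta|^{2p}.$$
Write $\zeta=\sum y_je^{i\nu\gamma_lt_j}$, with $y_j=O(J^{-1/2})$. Let $w=w_+-w_-$ with $|w|=2k$. The coefficient of index $w$ in $|\zeta|^{2p}$ is
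$$y^{w_+}\bar y^{w_-}\sum_{|\beta|=p-k}\frac{p!^2\,|y^\beta|^2}{(w_++\beta)!\,(w_-+\beta)!}=y^{w_+}\bar y^{w_-}\Big(\frac{p!^2M_0^{p-k}}{w_+!\,w_-!\,(p-k)!}+O(J^{-1})\Big).$$
Indeed, the multi-indices $\beta$ which repeat an index or meet the support of $w$ contribute $O(J^{-1})$ to the sum.

Take $a=M-M_0$ and sum over $p$. The main terms add up to $A!M^A$ when $k=0$, and to $A\cdot A!M^{A-1}y_j\bar y_{j'}$ when $k=1$. Finally, the four weights in $P_l$ have sum $1$, and their average of $i^k$ is $\mu_l$. ∎

By (4.1), the terms with $w\ne0$ oscillate rapidly in $\nu$. Hence $\int P_l\,d\nu\le1/2$ when $A,J,n_0$ are large.

### 4.3 The potential and its spectrum

We first produce small shifts of the eigenvalues, distributed according to $P_l$. For $l\ge l_0$ let $\Lambda=\exp(l^{1/4})$. For each $E$, consider on $[-\Lambda,\Lambda]$ the probability density
$$P_l(\nu,E)+\frac1{2\Lambda}\Big(1-\int P_l(\nu',E)\,d\nu'\Big).\tag{4.3}$$
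Take the inverse of its distribution function, defined for $y\in[0,1]$. Cut it off smoothly within $1/\Lambda$ of the endpoints and extend it periodically in $y$. Call the result $\Psi_l(E,y)$.

Since (4.3) is at least $1/(4\Lambda)$, each derivative of $\Psi_l$ is bounded by a power of $\Lambda$. We set
$$d_l(E)=\Psi_l\big(E,e^{\sqrt l}E^2\big).$$
Each derivative of $d_l$ grows more slowly than any positive power of $N_l$.

Next, choose a smooth function $\chi$ with $0\le\chi\le\frac12-\frac1{2m}$ and the following properties:

- it vanishes on $(-\infty,0]$;
- on $[0,\infty)$ it has period $\log\rho$ and mean $\frac12-\frac1m$;
- its zero set there is $[0,\log4]+\mathbb N\log\rho$;
- $\chi\gtrsim\exp(-\log^2y)$ at distance $y<1$ from this zero set.

This is possible because $Q$ is large. Define $W_0(0)=0$ and $W_0'(E)=\exp(-\int_0^{\log E}\chi)$.

On the *window* $[N_l^2,4N_l^2]$ we have $W_0'=1/\omega_l$. So there is $x_l\in[0,\omega_l)$ such that the numbers $\lambda_k^0=W_0^{-1}(k-\frac14)$ lying in this window satisfy $\lambda_k^0+x_l\in\omega_l\mathbb Z$.

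Take $\chi_1\in C_c^\infty((\frac13,6))$ equal to $1$ on $[\frac12,5]$. Define $D$, $W$ and $r$ by
$$D(E)=\sum_{l\ge l_0}\chi_1(E/N_l^2)\big(x_l+\gamma_ld_l(E/N_l^2)\big),\qquad W(E+D(E))=W_0(E),$$
$$r(v)=2\int_0^v\frac{W'(E)}{\sqrt{v-E}}\,dE.$$
For each $k$ we have $|D^{(k)}(E)|\le E^{1/2-k}$ when $E$ is large. If $l_0$ is large, this holds for all $E$ when $k\le10$.

It follows that $W'$ is an elliptic symbol of order $\frac1m-\frac12$, and that $EW''/W'\ge-\frac12+\frac1{4m}$. Now
$$r'(v)=2v^{-1/2}\int_0^1\Big(\tfrac12W'(vy)+vyW''(vy)\Big)\frac{dy}{\sqrt{1-y}}>0.$$
Thus $r$ is a symbol of order $1/m$ with $r'\asymp v^{1/m-1}$ at infinity, and $r(v)=4\sqrt v$ near $0$.

We let $V$ be the inverse function of $r$. It is increasing, equals $|x|^2/16$ near the origin, and satisfies (2.1) uniformly in $\mu$. Abel's formula gives
$$W(E)=\frac1\pi\int_0^{r(E)}\sqrt{E-V(r)}\,dr.\tag{4.4}$$

Let $\lambda_1<\lambda_2<\cdots$ be the radial eigenvalues of $H$. We say that $\lambda_k$ has level $l$ if $\rho^{l-1/2}\le\lambda_k^0<\rho^{l+1/2}$, omitting the lower bound for $l=0$. Let $\Pi_l$ be the corresponding spectral projector.

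For $\lambda$ of level $l$, let $\psi_\lambda$ be the eigenfunction with $\psi_\lambda(0)>0$ and $\|\psi_\lambda\|^{2}=(\omega_lN_l)^{-1}$. Put
$$\Gamma_lu=N_l^2|H^{-1}\Pi_lu|+(1+N_l^{-2}V)|\Pi_lu|+N_l^{-1}|\partial_r\Pi_lu|+N_l^{-2}|H\Pi_lu|.$$
For a small $c>0$, put $\varpi_l(r)=1$ if $r\le cR_l$, and $\varpi_l(r)=(N_lr)^{1/6}\langle r/R_l\rangle^{-m}$ otherwise.

**Lemma 4.2.** *For eigenvalues of level $l$, the following hold.*

*(i) $\lambda_k=W^{-1}(k-\frac14)+O(N_l^{-4/m})$, and $\lambda_{k+1}-\lambda_k\asymp\omega_l$.*

*(ii) $\Gamma_l\psi_\lambda\lesssim\langle N_lr\rangle^{-1}\varpi_l(r)$.*

*(iii) For some $c>0$ and all $r$ with $N_lr\le N_l^c$,*
$$\psi_\lambda(r)=(\omega_lW_0'(\lambda))^{-1/2}\psi(\lambda/N_l^2,N_lr)+O(N_l^{-c}),$$
*and likewise after applying $N_l^{-1}\partial_r$.*

**Proof.** See Section 9.1. ∎

For $l\ge l_0$, each $E$ in $\mathcal L_l=\delta_l\mathbb Z\cap[1+\delta_l,4]$ therefore labels an eigenvalue
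$$\lambda=N_l^2E+\gamma_ld_l(E)+O(N_l^{-c}).\tag{4.5}$$
We write $\psi_{l,E}$ for its eigenfunction.

## 5. The function spaces and their properties

Fix $\beta\in(\frac{11}{12},1)$ and $p_0\in(2,3)$ such that
$$3-2\beta<\frac2{p_0}\Big(1+\frac2m\Big).\tag{5.1}$$
Define $p_1$ by $\alpha/p_1+2/p_0=1$. Then $p_0<\alpha+1<q<p_1$.

Let $\Theta_l=\langle N_lr\rangle^{-\beta}\varpi_l$, and write $L_l^p$ for $L^p(\gamma_l\delta_l^{-1}dt)$. Divide the time axis into intervals of length $1/\gamma_l$, called *$l$-cells*. For such a cell $I$, set
$$[U]_{l,I}=\sup_{r>0}\ \max_{p\in\{p_0,p_1\}}\frac{\|U(\cdot,r)\|_{L_l^p(I)}}{\Theta_l(r)}.$$
We measure solutions and source terms by
$$\|u\|_{X_l}=a_l^{-1}\Big(\sum_I[\Gamma_lu]_{l,I}^{\alpha+1}\Big)^{1/(\alpha+1)},$$
$$\|S\|_{Y_l}=a_l^{-1}N_l^3\sup\Big\{\Big|\int\langle S,\varphi\rangle dt\Big|:\ \varphi=\Pi_l\varphi,\ \sup_I[\Gamma_l\varphi]_{l,I}\le1\Big\}.$$
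The norms $X$ and $Y$ are the suprema over $l$. The $Y_l$ norm is additive over $l$-cells.

For $l\ge l_0$, let $\mathcal H_l$ be $L^2((-2,2)\times\mathcal L_l)$, where each point of $\mathcal L_l$ has mass $\delta_l$. Define
$$\mathcal E_{l,j}f=a_l\delta_l\sum_E\psi_{l,E}\int e^{-i\nu\gamma_l(t-t_j)-iN_l^2Et}f(\nu,E)\,d\nu,$$
$$\mathcal A_{l,j}S(\nu,E)=a_l^{-1}N_l^3\int e^{i\nu\gamma_l(t-t_j)+iN_l^2Et}\langle S(t),\psi_{l,E}\rangle\,dt.$$
For $c$ supported in $\operatorname{supp}\chi_0$, define also
$$T_l(c,\tau)S=N_l^3\delta_l\sum_E\psi_{l,E}\iint c(\nu,E)e^{-i\nu\gamma_l(t-t'-\tau)-iN_l^2E(t-t')}\langle S(t'),\psi_{l,E}\rangle\,d\nu\,dt'.$$
Then $T_l(c,t_j-t_{j'})=\mathcal E_{l,j}\,c\,\mathcal A_{l,j'}$. We write $T_l^<$ when the integral is restricted to $t'<t$.

We shall use two facts. First, let $I$ be an interval of length at least $1/\omega_l$, and let $2\le p\le\infty$. Then
$$\Big\|\delta_l\sum_\lambda z_\lambda e^{-it\lambda}\Big\|_{L_l^p(I)}\lesssim(\gamma_l|I|)^{1/p}\Big(\delta_l\sum_\lambda|z_\lambda|^2\Big)^{1/2},\tag{5.2}$$
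where $\lambda$ runs over level $l$ or over $N_l^2\mathcal L_l$. For $p=2$ this is Ingham's upper bound for frequencies with gaps $\gtrsim\omega_l$. For $p=\infty$ it is the Cauchy–Schwarz inequality. Together with Lemma 4.2(ii), the case $p=2$ expresses the smoothing effect of order $1/m$.

Second, consider an operator
$$S\mapsto N_l^3\delta_l\sum_\lambda\psi_\lambda\int k_\lambda(t,t')\langle S(t'),\psi_\lambda\rangle\,dt'.$$
Pair its value at a fixed $r$ with a function of $t$. This shows that its $Y_l\to X_l$ norm between two cells is controlled by the $L_l^{p'}\to L_l^{\tilde p}$ norms, for $p,\tilde p\in\{p_0,p_1\}$, of the scalar kernels
$$\delta_l\sum_\lambda k_\lambda(t,t')\,z_\lambda,\qquad z_\lambda=\frac{D_1\psi_\lambda(r)\,D_2\psi_\lambda(r')}{\Theta_l(r)\Theta_l(r')}.\tag{5.3}$$
Here $D_1,D_2$ are among the four operators occurring in $\Gamma_l$. By Lemma 4.2,
$$|z_\lambda|\lesssim(\langle N_lr\rangle\langle N_lr'\rangle)^{\beta-1}.\tag{5.4}$$
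Since $p'<\tilde p$, the Christ–Kiselev lemma [C-K] allows us to restrict these scalar kernels to $t'<t$, at the cost of a constant.

**Lemma 5.1.** *(i) The maps $\mathcal E_{l,j}:\mathcal H_l\to X_l$ and $\mathcal A_{l,j}:Y_l\to\mathcal H_l$ have norm $\lesssim1$.*

*(ii) From a cell $I'$ to a cell $I$, the operators $T_l(c,\tau)$ and $T_l^<(c,\tau)$ have $Y_l\to X_l$ norm*
$$\lesssim\|c\|_{C^2}\langle\gamma_l\operatorname{dist}(I,I'+\tau)\rangle^{-2}.$$

**Proof.** (i) By (5.2), the norm of $\mathcal E_{l,j}f$ on a cell is controlled by the $H^1$ norm, on the corresponding unit interval, of the Fourier transform of $f$ in $\nu$. These norms are square summable by Plancherel's theorem. The bound for $\mathcal A_{l,j}$ follows by duality.

(ii) The Fourier transform of $c$ in $\nu$ has the stated decay, and so do its derivatives. Expand it near $I\times I'$ in a Fourier series in $(\gamma_lt,\gamma_lt')$. To each term of the resulting expansion of (5.3), apply (5.2) and its dual. ∎

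**Lemma 5.2.** *There is $\theta\in(0,1)$, depending only on $m,\alpha,Q$, such that for $\mathcal D$-valued functions $u,v$ and any weight $h(t)\ge0$,*
$$\|h(F(u)-F(v))\|_{Y_l}\lesssim(\|u\|_X+\|v\|_X)^\alpha\sum_k\theta^{|k-l|}\|h(u-v)\|_{X_k}.$$

**Proof.** See Section 9.2. ∎

## 6. The linear flow reduces to a sequence of echoes

On the time interval $[-1,0]$, let
$$\mathcal US(t)=-i\int_{-1}^te^{-i(t-t')H}S(t')\,dt'.$$

**Lemma 6.1.** *The $Y_l\to X_l$ norm of*
$$\Pi_l\mathcal U+i\sum_wT_l^<(c_w,w\cdot t)$$
*is $\lesssim1$, and it tends to zero as $l\to\infty$, uniformly in $n_0$ and $\mu$. The sum is empty for $l<n_0$.*

**Proof.** See Section 9.3. ∎

A family $(S_{l,j})$, indexed by $l\ge0$ and $j\ge(n_0-1)J$, will be called *admissible* if $S_{l,j}=\Pi_lS_{l,j}$ is supported in $\Delta_j$ and
$$\|h_jS_{l,j}\|_{Y_l}\le C_0\theta^{|l-n(j)|/2}.\tag{6.1}$$
For $l\ge n_0$, we attach to such a family *stored profiles* $g_{l,j}\in\mathcal H_l$. We start from $g_{l,(l-1)J}=0$ and use the recursion
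$$g_{l,j+1}=g_{l,j}-i\frac LJ\,\overline{b_{l,j}}\,\mathcal A_{l,j}S_{l,j}.\tag{6.2}$$
There is one exception: the value obtained at the end of stage $l-1$ is called $g_l^*$, and stage $l$ starts from $g_{l,lJ}=\mu_lg_l^*$. Set
$$v_j=\sum_{l\in\{n(j),n(j)+1\},\ l\ge n_0}\mathcal E_{l,j}(b_{l,j}g_{l,j}).$$

**Proposition 6.2.** *Given $\eta$, the following holds for $A,J,n_0$ large. If $(S_{l,j})$ is admissible and $\|S'\|_Y\le2\eta$, then, level by level,*
$$\mathcal U\Big(\sum S_{l,j}+S'\Big)=\sum_j1_{\Delta_j}(v_j+y_j)+u'.\tag{6.3}$$
*Each $y_j$ involves finitely many levels, and*
$$\|h_jv_j\|_X\lesssim C_0,\qquad\|h_jy_j\|_{X_l}\le\eta\,\theta^{|l-n(j)|/2},\qquad\|u'\|_X\lesssim\eta.\tag{6.4}$$

**Proof.** We work at a fixed level $l$.

By (4.1), the times $w\cdot t$ are separated by a number of cells which tends to infinity. Lemmas 5.1 and 4.1 then bound the norm of $\sum T_l^<(c_w,w\cdot t)$ by
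$$C\Big(\sum_w\|c_w\|_{C^2}^{\alpha+1}\Big)^{1/(\alpha+1)}+o(1)\lesssim1.$$
So $\mathcal U$ is bounded from $Y_l$ to $X_l$, and $\mathcal US'$ may be put in $u'$.

By (6.1), the events with $n(j)\notin[l/2,2l]$ contribute $o(1)$. If any event remains, then $l\ge(n_0-1)/2$, and the error in Lemma 6.1 contributes $o(1)$ as well. We are left with $l\ge n_0$ and the terms
$$-iT_l^<(c_w,w\cdot t)S_{l,j},\qquad l/2\le n(j)\le2l.$$
Up to negligible tails, such a term is localized near the time $w'\cdot t$, where $w'=e_j+w$. By (4.1), distinct $w'$ give times at distance at least $(3lJ)^{-K}$. This is much larger than $|\Delta_j|$ and $1/\gamma_l$. We may therefore add the contributions of distinct $w'$ in $\ell^{\alpha+1}$, with an error $o(1)$.

**Case 1: $w'$ is not a basis vector.** Suppose first that $w'$ is supported in the stages $l-1$ and $l$, and write $|w'|=2k+1$ with $k\ge1$. There are $O(J^{2k+1})$ such vectors.

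For each of them, $|w'-e_j|=2k$ for at most $k+1$ events, and $|w'-e_j|=2k+2$ for the others. By Lemma 4.1, its contribution is $O(J^{-k})$. The sum of the powers $\alpha+1$ is therefore
$$\sum_{k\ge1}O\big(J^{2k+1-k(\alpha+1)}\big)=O(J^{2-\alpha}).$$
If $j$ belongs to another stage, then $w'$ determines $j$ and $w\ne0$. By (6.1) the corresponding sum is $O(J)\,O(J^{1-\alpha})$. Since $\alpha>2$, all these terms go into $u'$ when $J$ is large.

**Case 2: $w=0$.** These terms define $y_j$. We have $\|c_0\|_{C^2}\lesssim1/A$ and $h_j(t)\lesssim h_j(t')\langle\gamma_l(t-t')\rangle$. So Lemma 5.1(ii) gives the bound in (6.4) when $A$ is large.

**Case 3: $w=e_j-e_{j'}$, acting on $S_{l,j'}$.** For $j<j'$ the term is $o(1)$, because of the restriction $t'<t$. For $j>j'$ this restriction may be removed with an error $o(1)$. The main terms in (4.2) then add up to $\Pi_lv_j$. The remainders contribute $O(J^{-1})$ at each of $2J$ events, and go into $u'$.

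It remains to estimate $h_jv_j$. On an $l$-cell, $h_j$ varies by $o(1)$. By Lemma 5.1(ii),
$$h_jT_l(c,t_j-t_{j'})S=T_l(c,t_j-t_{j'})\big(h_j(\cdot+t_j-t_{j'})S\big)+o(1)\|S\|_{Y_l}.$$
The translated weight is at most $2h_{j'}$. Lemma 5.1(i) and the bound $|\mu_l|\le1$ now give $\|h_jv_j\|_X\lesssim C_0$, with a constant independent of $d$.

Finally $h_j\ge j^K$ outside $\Delta_j$, so cutting $v_j$ and $y_j$ off to $\Delta_j$ costs $o(1)$. ∎

## 7. The contradiction argument

Let $j$ be an event of stage $n\ge n_0-1$. On $\mathcal H_n\times\mathcal H_{n+1}$, define
$$\mathcal E_j(f,f')=\mathcal E_{n,j}f+\mathcal E_{n+1,j}f',\qquad\mathcal M_j=(\mathcal A_{n,j},\mathcal A_{n+1,j})\circ F\circ\mathcal E_j.$$
With $\tau_n=2\pi/\omega_{n+1}$, we sample a triple $f$ by
$$\iota_nf=\Big(f^0+f^1\sum_{k=1}^{Q-1}e^{iN_n^2Ek\tau_n},\ \ \kappa f^+(\nu,\rho E)\Big).$$
Put $f_j=B_jG(s_j)$ and $v_j^\flat=\mathcal E_j\iota_nf_j$.

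**Lemma 7.1.** *(i) The maps $\mathcal M_j$ are uniformly Lipschitz from bounded subsets of $\mathcal H_n\times\mathcal H_{n+1}$ to $L^\infty$.*

*(ii) $\mathcal M_j(\iota_nf_j)=\iota_n\mathcal M(f_j)+o(1)$ in $L^\infty$, and $\|1_{\{h_j>2\}}v_j^\flat\|_X=o(1)$.*

*(iii) If $d$ is small in terms of $\varepsilon$ and $\|z\|\lesssim\varepsilon$, then the second component of $\mathcal M_j(\iota_nf_j+z)$ has oscillation $\lesssim\varepsilon^{\alpha+1}+o(1)$ on sets of diameter $d$.*

**Proof.** See Section 9.4. ∎

We start the solution at $t_*=-1/(n_0J)$, between the stages $n_0-1$ and $n_0$. Set
$$S^{\rm in}=\sum_{n(j)=n_0-1}1_{\{h_j\le2\}}\Pi_{n_0}F(v_j^\flat),\qquad u(t_*)=u_0=\mathcal US^{\rm in}(t_*).$$
By Lemma 5.2, the terms of $S^{\rm in}$ form an admissible family if $C_0$ is large.

The datum is a finite combination of eigenfunctions, hence a Schwartz function. By (5.2), a free solution $\varphi$ of level $l$ with unit $L^2$ norm satisfies
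$$[\Gamma_l\varphi]_{l,I}\lesssim N_l^{3/2}.\tag{7.1}$$
By duality, $\|H^{1/2}u_0\|\lesssim Ja_{n_0}N_{n_0}^{-1/2}$. This is $o(1)$, since $\alpha>2+4/m$. So the mass and energy are $o(1)$.

To prove Theorem 2.1, it suffices to contradict the following assumption:
$$\text{for every }\mu,\text{ the solution }u\text{ belongs to }C([t_*,0],\mathcal D).\tag{7.2}$$

Assume (7.2), and put $S=S^{\rm in}+1_{(t_*,0)}F(u)$. Then $u=\mathcal US$ on $[t_*,0]$. By (7.1) and Duhamel's formula in $\mathcal D$,
$$\|1_{(t_*,0)}u\|_{X_l}\le C(u)\gamma_lN_l^{-1/2}.$$
Lemma 5.2 then shows that
$$\|S\|_{Y_l}\to0\ \text{ as }l\to\infty,\qquad T\mapsto1_{\{t<T\}}S\ \text{ is continuous in }Y\text{ on }[t_*,0].\tag{7.3}$$

For $l\ge n_0$, define
$$\tilde g_l=-i\frac LJ\sum_{n(j)=l-1}\overline{b_{l,j}}\,\mathcal A_{l,j}(1_{\Delta_j}S).$$
Let $x_{l,k}$ be the average of $\tilde g_l$ with weight $1_\Omega\pi_k$, for the measure of $\mathcal H_l$. Let $\operatorname{pr}$ be the projection of $\mathbb C$ onto the disc $|z-4|\le2$. Then
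$$\mu\longmapsto\Big(\sum_k\frac{\pi_k}{\operatorname{pr}(x_{l,k})}\Big)_{l\ge n_0}\tag{7.4}$$
maps the parameter set into itself.

This map is continuous. On a bounded set, $V$ depends continuously on finitely many $\mu_l$, and the bounds (2.1) are uniform. Hence $H:\mathcal D\to L^2$ depends strongly continuously on $\mu$, with uniformly equivalent graph norms. It follows that each eigenfunction is continuous in $\mathcal D$, and that $e^{-itH}$ is strongly continuous on $\mathcal D$. By (7.2) and Gronwall's lemma, $u$ depends continuously on $\mu$, and so does each $x_{l,k}$.

By the Schauder–Tychonoff theorem, (7.4) has a fixed point. We take it as our $\mu$ from now on.

## 8. End of the proof of Theorem 2.1

For $t_*\le T<0$, let $\Xi(T)$ be the infimum of
$$\Big\|1_{\{t<T\}}S-\sum S_{l,j}\Big\|_Y$$
over all admissible families. By (7.3), $\Xi$ is continuous. Also $\Xi(t_*)=0$.

**Proposition 8.1.** *If $\Xi(T)<2\eta$, then $\Xi(T)\le\eta$. Moreover $|x_{n+1,k}-4|\le2$ for every $k$ and every stage $n\ge n_0-1$ completed before $T$.*

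Granting this, continuity gives $\Xi\le\eta$ on $[t_*,0)$. So $|x_{l,k}|\ge2$ for all $l\ge n_0$. But $\|\tilde g_l\|_{\mathcal H_l}\lesssim\|S\|_{Y_l}\to0$ by (7.3). This contradiction proves Theorem 2.1, with $T^*\le|t_*|$.

**Proof of Proposition 8.1.** Choose an admissible family whose remainder is smaller than $2\eta$. On $(t_*,T)$ the solution has the decomposition (6.3).

For $j$ of stage $n\ge n_0$, put
$$\mathbf g_j=(1_\Omega g_{n,j},\,g_{n+1,j}),\qquad\mathbf b_j=(b_{n,j},\,b_{n+1,j}),\qquad\epsilon_j=\|\mathbf g_j-\iota_nG(s_j)\|.$$

**Step 1: the error within a stage.** Suppose that $\Delta_j\subset(t_*,T)$. By (6.4) and Lemmas 5.1 and 5.2,
$$\big\|(\mathcal A_{n,j}S_{n,j},\ \mathcal A_{n+1,j}S_{n+1,j})-\mathcal M_j(\mathbf b_j\mathbf g_j)\big\|\lesssim\eta.\tag{8.1}$$
On the other hand, Riemann sums for (3.3) give
$$\Big\|G(s_j)-G(0)+i\frac LJ\sum_{nJ\le j'<j}\overline{B_{j'}}\,\mathcal M(f_{j'})\Big\|_{L^\infty}\le\eta\tag{8.2}$$
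when $J$ is large. The same holds for $G(L)$ and the sum over the whole stage.

Compare (6.2) with (8.2), using Lemma 7.1(i) and (ii). We obtain
$$\epsilon_j\lesssim\epsilon_{nJ}+\eta+J^{-1}\sum_{nJ\le j'<j}\epsilon_{j'}.$$
The discrete Gronwall lemma yields
$$\epsilon_j\lesssim\epsilon_{nJ}+\eta,\tag{8.3}$$
provided the events preceding $j$ are completed.

**Step 2: the error is reduced between stages.** Suppose that stage $n$ is completed and that $\epsilon_j\le\varepsilon$ throughout it. By (8.1), both $g_{n+1}^*$ and $\tilde g_{n+1}$ lie within $C\eta$, in $\mathcal H_{n+1}$, of
$$\hat g=-i\frac LJ\sum_{n(j)=n}\overline{b_{n+1,j}}\,\big[\mathcal M_j(\iota_nf_j+z_j)\big]_2,\qquad\|z_j\|\lesssim\varepsilon.$$
For $n=n_0-1$ this holds with $z_j=0$, by the definition of $S^{\rm in}$.

By Lemma 7.1(i), (ii), (8.2) and Proposition 3.3, we have $|\hat g-4|\le1+C\varepsilon$ on $\Omega$. The numbers $x_{n+1,k}$ differ from the averages of $\hat g$ by at most $C_d\eta$. So $|x_{n+1,k}-4|\le2$. Since $\mu$ is a fixed point,
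$$\mu_{n+1}=\sum_k\pi_k/x_{n+1,k}.$$
Lemma 7.1(iii) now gives $|\mu_{n+1}\hat g-1|\lesssim\varepsilon^{\alpha+1}+C_d\eta$ on $\Omega$. Therefore
$$\epsilon_{(n+1)J}\lesssim\varepsilon^{\alpha+1}+C_d\eta.\tag{8.4}$$

Choose $\varepsilon$, then $d$, then $\eta$ small. By induction, (8.3) and (8.4) imply that $\epsilon_j\le\varepsilon$ whenever $\Delta_j$ meets $(t_*,T)$. This also proves the assertion about $x_{n+1,k}$.

**Step 3: a better decomposition.** Set $u_j=v_j+y_j$. For the events just considered, $\|u_j-v_j^\flat\|_X\lesssim\varepsilon$. On $(t_*,T)$ we have the identity
$$F(u)=\sum_j1_{\Delta_j}\big(F(u_j+u')-F(u')\big)+F(u').\tag{8.5}$$
The last term has $Y$ norm $\lesssim\eta^{\alpha+1}$, which is at most $\eta$.

We estimate the $j$-th term of the sum by Lemma 5.2, with the weight $h_j$.

On $\{h_j\le2\}$ we use $\|u_j\|_{X_k}\lesssim\theta^{|k-n(j)|/2}$, where the constant depends only on $v_j^\flat$. We get the bound $C_1\theta^{|l-n(j)|/2}$ in $Y_l$, with $C_1$ independent of $C_0$.

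On $\{h_j>2\}$, both $u_j$ and $u'$ have $X$ norm $\lesssim\varepsilon$, by Lemma 7.1(ii). With (6.4), we get the bound $C\varepsilon^\alpha C_0\theta^{|l-n(j)|/2}$.

Thus (6.1) holds if $C_0\ge2C_1$ and $\varepsilon$ is small. Together with the terms of $S^{\rm in}$, (8.5) provides an admissible family whose remainder is at most $\eta$. ∎

## 9. Appendix

### 9.1 Proof of Lemma 4.2

Put $r=R_lx$ and $h=\delta_l$. The function $y=r\psi_\lambda$ solves
$$h^2y''=fy,\qquad y(0)=0,\qquad f(x)=N_l^{-2}(V(R_lx)-\lambda).$$
Since $m>2$, $f$ is bounded in $C^2$ up to $x=0$. It has a single zero $x_0\asymp1$. For $x\gtrsim1$ it satisfies uniform symbol bounds, and $f'\asymp x^{m-1}$.

Define $\xi$ by $\xi\xi'^2=f$, $\xi(x_0)=0$ and $\xi'>0$. The error control function of [Ol, Chapter 11, Theorem 3.1] then has uniformly bounded variation. That theorem states that the decaying solution is a multiple of
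$$(\xi/f)^{1/4}\big(\mathrm{Ai}(h^{-2/3}\xi)+\text{error}\big),$$
where the error and its derivative are $O(h)$ relative to the corresponding Airy envelopes.

By (4.4), the Airy phase at $x=0$ is $\pi W(\lambda)+\pi/4$. The boundary condition and a count of zeros give $W(\lambda_k)=k-\frac14+O(h)$. Since $\omega_l\delta_l=N_l^{-4/m}$, this proves (i).

Integrating $y^2$ shows that, for an eigenfunction of unit norm, the amplitude of $y$ near the origin is
$$(\pi\sqrt\lambda\,W'(\lambda))^{-1/2}(1+O(h^c)).$$
Relative to this amplitude, $y$ is $O(1)$ for $x\le x_0/2$ and $O(h^{-1/6})$ everywhere, while $hy'$ is $O(1)$. Both decay like $e^{-cx/h}$ for $x\ge2x_0$. This gives (ii); for $N_lr\le1$ one uses $\partial_r(r\partial_ry-y)=r(V-\lambda)y$.

For (iii), note that $V\le1$ in the region considered, and compare $y$ with $\sin(r\sqrt\lambda)$ by Duhamel's formula.

For bounded $l$, the estimates follow from simplicity and exponential decay. Indeed, as $l_0\to\infty$, $V$ converges to the fixed potential corresponding to $D=0$. ∎

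### 9.2 Proof of Lemma 5.2

We first show that, for some $\theta_0<1$, every $k$-cell $I$ and all $U,\varphi\ge0$,
$$N_l^3\int_I\!\int(a_kU)^\alpha\varphi^2\,r^2dr\,dt\lesssim\theta_0^{|k-l|}[U]_{k,I}^\alpha\max_{I'\cap I\ne\emptyset}[\varphi]_{l,I'}^2.\tag{9.1}$$
Apply Hölder's inequality in time, with $\alpha/p+2/\tilde p=1$. The constant obtained is
$$(\delta_l/\delta_k)^{2/\tilde p}N_l^3\int\Theta_k^\alpha\Theta_l^2\,r^2dr,\tag{9.2}$$
up to powers of $\gamma_k/\gamma_l$. These powers are harmless when $l_0$ is large.

If $k\le l$, take $\tilde p=p_0$. We have
$$\varpi_k\lesssim\langle N_kr\rangle^{1/6}\langle r/R_k\rangle^{-m},\qquad\varpi_l\lesssim\langle N_kr\rangle^{1/6}\langle r/R_k\rangle^{m/12}.$$
Since $q(\beta-\frac16)>3$, (9.2) is $\lesssim(\delta_l/\delta_k)^{2/p_0}(N_l/N_k)^{3-2\beta}$. This decays geometrically by (5.1).

If $k\ge l$, take $\tilde p=q$. Use $\Theta_k^\alpha\lesssim(N_kr)^{-3/2}$ and $\Theta_l\lesssim\langle N_lr\rangle^{1/6-\beta}$. Then (9.2) is
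$$\lesssim(N_k/N_l)^{\frac2q(1+\frac2m)-\frac32}\le(N_k/N_l)^{-1/2}.$$
This proves (9.1).

Now let $\varphi$ be a test function for $Y_l$, and write $u_{\le l}=\sum_{k\le l}\Pi_ku$. We use
$$\langle F(u),\varphi\rangle=\langle F(u)-F(u_{\le l}),\varphi\rangle+N_l^{-2}\langle HF(u_{\le l}),N_l^2H^{-1}\varphi\rangle,$$
together with
$$HF(u)=F'(u)Hu-F''(u)(\partial_ru,\partial_ru)-\alpha VF(u).$$
Set
$$U=\sum_k(\Gamma_ku+\Gamma_kv),\qquad Z=h\sum_k\Gamma_k(u-v).$$
Let $U',Z'$ be the same sums with the extra factors $\min(1,N_k^2/N_l^2)$. We have $N_l^{-1}|\partial_ru_{\le l}|\le(UU')^{1/2}$, and similarly for $v$ and $u-v$. Since $F$ is $C^3$, we obtain
$$|\langle h(F(u)-F(v)),\varphi\rangle|\lesssim\int\big(U^\alpha Z'+U^{\alpha-1}ZU'\big)\Gamma_l\varphi\;r^2dr.\tag{9.3}$$

Next, $a_lN_l^{-3/2}\asymp\gamma_l^{1/\alpha}N_l^{-s}$, where $s=\frac32-\frac1\alpha(1+\frac2m)$ lies in $(0,2)$. So
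$$\min(1,N_{k'}^2/N_l^2)\,\frac{a_{k'}N_{k'}^{-3/2}}{a_lN_l^{-3/2}}$$
decays geometrically in $|k'-l|$.

Apply the Cauchy–Schwarz inequality, then (9.1) twice, then Hölder's inequality in the sum over cells. For some $\theta_1<1$ and any functions $f,g$, we get
$$a_l^{-1}N_l^3\min\Big(1,\frac{N_{k'}^2}{N_l^2}\Big)\iint(\Gamma_kf)^\alpha\,\Gamma_{k'}g\,\Gamma_l\varphi\;r^2dr\,dt\lesssim\theta_1^{|k-l|+|k'-l|}\|f\|_{X_k}^\alpha\|g\|_{X_{k'}}.$$
Finally, apply the Hölder and Minkowski inequalities in $L^\alpha$ to (9.3), with the weights $Z'\Gamma_l\varphi$ and $U'\Gamma_l\varphi$. The lemma follows with $\theta=\theta_1^{1/\alpha}$. ∎

### 9.3 Proof of Lemma 6.1

For $l<l_0$ the cells have length one, and the bound follows from (5.2) and (5.3). For $l\ge l_0$ we show that the norm decays faster than any power of $l$. The constants below may depend on $d,A,J,K$, but not on $l_0,n_0,\mu$, so this suffices.

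We must estimate (5.3) with $k_\lambda=k_\lambda(t-t')$. For the eigenvalues in (4.5),
$$k_\lambda(t)=e^{-it\lambda}-e^{-iN_l^2Et}\int e^{-i\nu\gamma_lt}P_l(\nu,E)\,d\nu.$$
For the others, $k_\lambda(t)=e^{-it\lambda}$. Let $\epsilon=1/\lceil\exp(l^{1/8})\rceil$. We claim that
$$\Big|\delta_l\sum_\lambda k_\lambda(t)z_\lambda\Big|\le C\Lambda^{-c}\qquad\text{for }\epsilon/\gamma_l\le|t|\le1.\tag{9.4}$$

By (5.4), we may assume that $N_lr,N_lr'\le\Lambda$. Lemma 4.2(iii) then allows us to replace $z_\lambda$ by a function of $\lambda/N_l^2$ with $C^1$ norm at most $\Lambda^C$.

We use summation by parts and van der Corput's bound
$$\Big|\sum_ke^{i\phi(k)}\Big|\le C\big(bny^{1/2}+y^{-1/2}\big),$$
valid when $y\le|\phi''|\le by$ on an interval of length $n\ge1$. There are three groups of eigenvalues.

**In the window.** Use (4.5), and expand $e^{-i\gamma_lt\Psi_l(E,y)}$ in a Fourier series in $y$. By (4.3), its mean is
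$$\int e^{-i\nu\gamma_lt}P_l\,d\nu+O\big((\epsilon\Lambda)^{-1}\big),$$
and the main term cancels the subtracted one.

The coefficient of index $p\ne0$ has $C^1$ norm at most $\Lambda^Cp^{-2}$. It comes with the phase $2\pi pe^{\sqrt l}E^2-N_l^2Et$. These terms contribute at most
$$\Lambda^C\big(\delta_le^{\sqrt l/2}+e^{-\sqrt l/2}\big).$$

**Outside the window, within relative distance $1/\Lambda$.** The contribution is at most $C/\Lambda$, by counting.

**The remaining eigenvalues.** Take $\phi(k)=tW^{-1}(k-\frac14)$. Its second derivative has size $|t|\,\omega_l\delta_l\,(\chi+O(N_l^{-1}))$. Here $e^{-C\sqrt l}\le\chi\le1$ and $\omega_l\delta_l=N_l^{-4/m}$. So these eigenvalues contribute at most $CN_l^{-c}$. This proves (9.4).

Now divide each cell into intervals of length $\epsilon/\gamma_l$.

On equal or adjacent intervals, (5.2) bounds the $L_l^{p'}\to L_l^{\tilde p}$ norm by $C\epsilon^{1/p+1/\tilde p}$. Since $p'\le\tilde p$, the same bound holds for the sum of these blocks.

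On any other pair of intervals, (5.2) gives a bounded norm for all $p,\tilde p\in[2,\infty]$, while (9.4) gives a small one for $p=\tilde p=\infty$. By interpolation, the norm is at most $C\Lambda^{-c'}$ for $p,\tilde p\in\{p_0,p_1\}$.

The total norm is therefore at most $C\gamma_l(\epsilon^{2/p_1}+\epsilon^{-2}\Lambda^{-c'})$, which has the required decay. ∎

### 9.4 Proof of Lemma 7.1

By Lemma 5.1, the $L_n^{\alpha+1}$ norm in time of $a_n^{-1}\mathcal E_jf$ is $\lesssim\langle N_nr\rangle^{1/6-\beta}\|f\|$. The eigenfunctions in $\mathcal A_{n,j}$ and $\mathcal A_{n+1,j}$ are bounded by the same weight. Since $a_n^\alpha=2\pi\gamma_n/\delta_n$ and $q(\beta-\frac16)>3$, this proves (i). It also shows that large $N_nr$ contributes uniformly little.

The $f_j$ lie in a fixed compact set of continuous triples. By (i), it suffices to prove (ii) for a fixed smooth triple $f$.

We have $\gamma_{n+1}/\gamma_n\to1$, $a_{n+1}\kappa\rho^{-5/4}/a_n\to1$, and $\psi(\rho E,r)=\rho^{1/4}\psi(E,\sqrt\rho\,r)$. For bounded $N_nr$, Lemma 4.2(iii) and Poisson summation therefore give
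$$a_n^{-1}\mathcal E_j\iota_nf=\sum_{k\in\mathbb Z}\mathcal E(f^{[k]}+f^+)\big(\gamma_n(t-t_j),\,N_n^2(t-k\tau_n),\,N_nr\big)+o(1)\tag{9.5}$$
in $L_n^{\alpha+1}$. Here $f^{[k]}=f^0$ if $Q$ divides $k$, and $f^{[k]}=f^1$ otherwise.

The terms decay rapidly in their first two variables, and $N_n^2\tau_n\to\infty$. So $F$ may be applied term by term, up to $o(1)$.

Since $\gamma_n\tau_n\to0$, each residue class of $k$ modulo $Q$ gives a Riemann sum in $\sigma=\gamma_n(t-t_j)$, with step $2\pi\gamma_n/\omega_n=a_n^\alpha N_n^{-2}$. Its contribution is
$$e^{iN_n^2Ek\tau_n}\mathcal N(f^{[k]}+f^+)(\nu,E)$$
to the first component, and $\kappa\,\mathcal N(f^{[k]}+f^+)(\nu,\rho E)$ to the second. Summing over the classes gives $\iota_n\mathcal M(f)$.

On $\{h_j>2\}$ we have $\gamma_n|t-t_j|\to\infty$. The second assertion of (ii) then follows from the proof of Lemma 5.1(i).

For (iii), use
$$|F(v_j^\flat+\mathcal E_jz)|\lesssim|v_j^\flat|^{\alpha+1}+|\mathcal E_jz|^{\alpha+1}.$$
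The second term contributes $\lesssim\varepsilon^{\alpha+1}$ to the integral defining $\mathcal A_{n+1,j}$. By (9.5), so does the first term outside a region
$$\gamma_n|t-t_j|+N_n^2\operatorname{dist}(t,\tau_n\mathbb Z)+N_nr\le C_\varepsilon.$$
For $E\in\mathcal L_{n+1}$, the function $e^{iN_{n+1}^2Et}$ has period $\tau_n$. Hence, in this region, the test function
$$e^{i\nu\gamma_{n+1}(t-t_j)+iN_{n+1}^2Et}\psi_{n+1,E}(r)$$
varies by at most $C_\varepsilon'd+o(1)$ when $(\nu,E)$ varies by $d$. Taking $d$ small proves (iii). ∎
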